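\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}

\title{Mass equidistribution in the depth aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mass of Siegel Hecke cusp forms of degree $g$ and weight at least $g+1$, new of level $p^n$, equidistributes on the Siegel modular variety as $n\to\infty$. For every $g$, this settles the depth aspect of the analogue of a conjecture of Kowalski--Michel--VanderKam. We deduce it from a theorem for all simply connected almost simple groups over $\Q$ and all parabolic level structures, which applies to cusp forms whose unramified components have the shape predicted by Arthur.
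\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection*{The level aspect}
The quantum unique ergodicity conjecture of Rudnick--Sarnak \cite{RS} was proved for Hecke--Maass forms on the modular surface by Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound}. Holowinsky--Soundararajan \cite{HS} proved its analogue for holomorphic forms of large weight. Kowalski--Michel--VanderKam \cite{KMV} conjectured a version in which the level grows: the mass of a newform on $\Gamma_0(N)$, pushed forward to the modular surface, should equidistribute as $N\to\infty$. Nelson \cite{Nel11} proved this for squarefree $N$, and Nelson--Pitale--Saha \cite{NPS} for all $N$, including the \emph{depth aspect} $N=p^n$ with $p$ fixed. See Hu \cite{Hu} and Nelson \cite{Nel18} for further results on $\GL_2$ and its inner forms.

\subsubsection*{Higher rank}
Cogdell--Luo \cite{CL} formulated the mass equidistribution conjecture for Siegel cusp forms of degree $g$ and large weight. For $g>1$ no analogue of Watson's triple product formula is known, and Fourier coefficients are not multiplicative, so neither half of the method of \cite{HS} is available. J\"a\"asaari--Lester--Saha \cite{JLS} discuss these obstacles, and prove the conjecture for Saito--Kurokawa lifts under the generalized Riemann hypothesis. On compact quotients of higher rank, Silberman--Venkatesh \cite{SV} treat the eigenvalue aspect for division algebras of prime degree, and Nelson--Venkatesh \cite{NV} treat averages of high frequency vectors in a fixed representation. We know of no published equidistribution theorem in the level aspect for individual Siegel cusp forms of degree $g>1$.

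\subsubsection*{}
We are concerned with two questions.
\begin{enumerate}
\item\label{Q1} Does the mass of Siegel newforms of level $p^n$ equidistribute as $n\to\infty$?
\item\label{Q2} On a general semisimple group, which conditions at $p$ force equidistribution?
\end{enumerate}

\subsubsection*{Our results}
Let $\mathbb H_g$ be the Siegel upper half space. Let $\Gamma_0(N)\subset\Sp_{2g}(\Z)$ consist of the matrices whose lower left block is divisible by $N$. The \emph{mass} of a non-zero cusp form $F$ of weight $k$ on $\Gamma_0(N)$ is the probability measure on $\Gamma_0(N)\backslash\mathbb H_g$ whose density with respect to the invariant measure is proportional to $|F(Z)|^2\det(\mathrm{Im}\,Z)^k$. We answer \eqref{Q1} in all weights $k\geqslant g+1$.

\begin{theorem}[Theorem \ref{siegel}]
Fix $g\geqslant1$, a prime $p$, and $N_0\geqslant 1$ prime to $p$. For $n$ in an infinite set of positive integers, let $F_n\neq0$ be a Siegel cusp form of degree $g$ and weight $k_n\geqslant g+1$ on $\Gamma_0(N_0p^n)$. Suppose that $F_n$ is a Hecke eigenform at the primes not dividing $N_0p$, and is orthogonal to the cusp forms on $\Gamma_0(N_0p^{n-1})$. Then, as $n\to\infty$, the pushforward of the mass of $F_n$ to $\Gamma_0(N_0)\backslash\mathbb H_g$ converges to the invariant probability measure.
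\end{theorem}

The weights may vary freely, $p=2$ is allowed, and the $F_n$ may be lifts or non-lifts.

For \eqref{Q2}, let $G$ be simply connected and almost simple over $\Q$, with $G(\Q_p)$ non-compact, and let $K(n)\subset G(\Q_p)$ be the principal congruence subgroups. Our condition is that the level of the form should exceed the level of the representation it generates by an unbounded amount.

\begin{theorem}[Theorem \ref{main} and Corollary \ref{parabolic}]
Let $\varphi_j$ be cusp forms of norm one on $G(\Q)\backslash G(\A)$. Suppose that, outside a fixed finite set of places, they are spherical Hecke eigenforms, of Arthur type at the primes where $G$ is split. Suppose also that the representation of $G(\Q_p)$ generated by $\varphi_j$ has a bounded number of isomorphism classes of irreducible constituents. Then the measures $|\varphi_j|^2dx$ equidistribute in each of the following cases.
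\begin{enumerate}
\item Each of these constituents has a non-zero $K(d_j)$-fixed vector, $\varphi_j$ is orthogonal to the $K(n_j)$-fixed vectors, and $n_j-d_j\to\infty$.
\item The form $\varphi_j$ is new of level $p^{n_j}$ with respect to a fixed proper parabolic subgroup of $G_{\Q_p}$, and $n_j\to\infty$.
\end{enumerate}
\end{theorem}

Arthur type is defined in Section \ref{ss:negative}. It allows non-tempered forms, and Arthur's conjectures predict that it always holds. For the Siegel forms above it follows from known results, chiefly the classification \cite{Art}, whose last missing inputs are supplied by the preprints \cite{AGIKMS,HD}. For Maass forms on $\SL_r$ it amounts to the Ramanujan conjecture, so there our theorem is conditional. We obtain no rate of convergence, and we do not treat squarefree levels.

The proof has three parts. In Section \ref{s:inv} we use Howe's orbit method \cite{Howe} and an intertwining argument to write any limit measure as an average of measures invariant under $p$-adic unipotent flows. The plan of combining the orbit method with Ratner's theorem is due to Nelson--Venkatesh \cite{NV}. They work with regular nilpotent elements, while ours can be arbitrary, so we must exclude orbits of subgroups of any size. This is done in Section \ref{s:sing}, using Hecke operators at one prime and convexity in the building. The use of Hecke operators against concentration goes back to \cite{RS}; see also \cite{SV,STS}. In Section \ref{s:cusp} we exclude escape of mass. As in \cite{Sound} this uses Hecke operators at many primes, which we combine with a convex weight of the kind used in Carleman estimates.

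\section{Notation}

\subsection{Groups and measures}
Let $G\subset\SL_r$ be a connected, simply connected, semisimple group which is almost simple over $\Q$. Let $p$ be a prime with $G(\Q_p)$ non-compact. Put $X=G(\Q)\backslash G(\A)$, with invariant probability measure $dx$, and write $R$ for right translation. For a prime $\ell$ put $K_\ell=G(\Q_\ell)\cap\SL_r(\Z_\ell)$. Let $K(m)$ be the kernel of reduction modulo $p^m$ on $K_p$.

Let $P=MN$ be a minimal parabolic $\Q$-subgroup. Fix a finite set of places $S\supset\{\infty,p\}$, so large that for $\ell\notin S$ the group $K_\ell$ is hyperspecial, with vertex in the apartment of a maximal $\Q_\ell$-split torus of $M$. Put
\[K^S=\prod_{\ell\notin S}K_\ell,\qquad G_S=\prod_{v\in S}G(\Q_v),\qquad\Gamma=G(\Q)\cap G_SK^S.\]
A non-compact almost simple factor $G^+$ of $G(\Q_p)$ is generated by one-parameter unipotent subgroups, and $G(\Q)G^+$ is dense in $G(\A)$ by strong approximation \cite[Chapter 7]{PR}. Thus $X/K^S=\Gamma\backslash G_S$, and $\Gamma G^+$ is dense in $G_S$.

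A \emph{test function} is a bounded continuous function on $X$ fixed by some $K(m)$. Probability measures on $X$ \emph{equidistribute} if they converge to $dx$ against all bounded continuous functions. \emph{Vague} convergence is convergence against compactly supported continuous functions. If $G$ is anisotropic, every automorphic form counts as a cusp form.

\subsection{Negative representations}\label{ss:negative}
Let $\ell\notin S$ be a prime at which $G$ is split. Choose a Borel subgroup $TU$ of $G_{\Q_\ell}$ such that the vertex of $K_\ell$ lies in the apartment of $T$. Let $I\subset K_\ell$ be the corresponding Iwahori subgroup, put $U^0=U(\Q_\ell)\cap K_\ell$, and let $D$ be the order of the absolute Weyl group.

Let $\pi$ be an irreducible unramified representation of $G(\Q_\ell)$, so that $\dim\pi^I\leqslant D$. For a dominant cocharacter $\lambda$ of $T$, put $a=\lambda(\ell)$ and $q_\lambda=[U^0:aU^0a^{-1}]$. Define an operator on $\pi^I$ by
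\[\Theta_\lambda=q_\lambda^{-1/2}\sum_{u\in U^0/aU^0a^{-1}}\pi(ua).\]
Then $\Theta_{m\lambda}=\Theta_\lambda^m$, and the eigenvalues of $\Theta_\lambda$ are those of $a$ on the normalized Jacquet module of $\pi$ \cite{Cas}. Following \cite{MT}, we call $\pi$ \emph{negative} if these eigenvalues have absolute value at least one for every dominant $\lambda$. By Casselman's criterion, this says that the Iwahori--Matsumoto dual of $\pi$ is tempered.

We say that $\pi$ is of \emph{Arthur type} if its Satake parameter has the form $s\,\iota(\mathrm{diag}(\ell^{1/2},\ell^{-1/2}))$, where $\iota:\SL_2(\mathbb C)\to\widehat G$ is algebraic and $s$ lies in a compact subgroup of the centralizer of $\iota$. We use the following known result.

\begin{proposition}[\cite{KL,BM}]\label{arthurneg}
An unramified representation of Arthur type is negative.
\end{proposition}

The references treat adjoint groups. The statement for $G$ follows by lifting $s$ and $\iota$ to the simply connected cover of $\widehat G$, and pulling back the resulting representation of the adjoint group. For $\Sp_{2g}$ see also \cite{MT}.

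We fix a set $\mathcal P$ of primes outside $S$, of positive lower natural density, at which $G$ is split. The set of all such primes qualifies, by Chebotarev's theorem.

\begin{definition}
A \emph{negative eigenform} is a non-zero $K^S$-fixed cusp form on $X$ which, for each $\ell\in\mathcal P$, generates an irreducible negative representation of $G(\Q_\ell)$.
\end{definition}

Let $\varphi$ be a negative eigenform, $\ell\in\mathcal P$, $\lambda$ dominant and $a=\lambda(\ell)$. The following hold.
\begin{enumerate}[(N1)]
\item\label{N1} We have $Q(\Theta_\lambda)\varphi=0$ for a polynomial $Q(z)=\prod_i(1-z/\alpha_i)$ of degree at most $D$, with all $|\alpha_i|\geqslant1$.
\item\label{N2} For $x\in X$,
\[|\varphi(x)|^2\leqslant4^D\sum_{i=1}^D\ \sum_{u\in U^0/a^iU^0a^{-i}}|\varphi(xua^i)|^2.\]
\item\label{N3} Let $\mathcal E_\lambda$ consist of $a$ and of representatives for the non-trivial cosets in $aK_\ell a^{-1}K_\ell/K_\ell$. There is a constant $C_\lambda$, independent of $\varphi$ and $x$, such that
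\[|\varphi(x)|^2\leqslant C_\lambda\sum_{g\in\mathcal E_\lambda}|\varphi(xg)|^2.\]
\item\label{N4} Every non-zero vector in the span of the $G(\Q_p)$-translates of $\varphi$ is a negative eigenform.
\end{enumerate}
Indeed, (N\ref{N1}) is the Cayley--Hamilton theorem. The absolute values of the coefficients of $Q$ sum to at most $2^D$, so Cauchy--Schwarz gives (N\ref{N2}). For (N\ref{N3}), evaluate at $xa$ the eigenvalue equation for the double coset $K_\ell a^{-1}K_\ell$, whose eigenvalue is bounded by its degree. Finally, (N\ref{N4}) holds because $G(\Q_p)$ commutes with $G(\Q_\ell)$.

\section{Unipotent invariance of limit measures}\label{s:inv}

Let $\g=\Lie(G)\otimes\Q_p$, let $\Lambda=\g\cap\mathrm M_r(\Z_p)$, and let $\Sigma$ be the compact set $\Lambda\setminus p\Lambda$. The group $G(\A)$ acts on $X\times\Sigma$ through the first factor. An \emph{arithmetic limit} is a finite measure on $X\times\Sigma$ which is a vague limit of finite sums of measures $|\varphi|^2dx\otimes\delta_e$, with $\varphi$ a negative eigenform and $e\in\Sigma$. This section establishes the following.

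\begin{thm}\label{lift}
Let $\varphi_j$ be negative eigenforms of norm one, and let $d_j,n_j\geqslant 0$ satisfy $n_j-d_j\to\infty$. Suppose that $\varphi_j$ generates a multiple of an irreducible representation $\pi_j$ of $G(\Q_p)$ with $\pi_j^{K(d_j)}\neq0$, and that $\varphi_j$ is orthogonal to $L^2(X)^{K(n_j)}$.

Then any vague limit of the $|\varphi_j|^2dx$ is the projection to $X$ of an arithmetic limit $\nu$ with the following property. If $(\nu_e)_{e\in\Sigma}$ is the disintegration of $\nu$ over $\Sigma$, then for almost every $e$ the element $e$ is nilpotent and $\nu_e$ is invariant under $\exp(\Q_pe)$.
\end{thm}

\subsection{The orbit method}
Let $\kappa$ be the Killing form on $\g$, and put $\gamma(\xi)=\kappa(\xi,\xi)/2$. Fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$, and write $L^\perp$ for the dual of a lattice $L$ under $\kappa$. Choose $c_0\geqslant0$ with $\Lambda\subset\Lambda^\perp\subset p^{-c_0}\Lambda$. We have $K(m)=\exp(p^m\Lambda)$ for $m\geqslant2$. Give $\g$ its self-dual Haar measure, and $G(\Q_p)$ the Haar measure which corresponds to it under $\exp$.

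Call a lattice $L$ \emph{small} if it lies in a $G(\Q_p)$-conjugate of $p^4\Lambda$ and $[L,L]\subset p^4L$. Then $\exp L$ is a compact open subgroup. A compact set $\Omega\subset\g$ is \emph{adapted to $L$} if it is stable under translation by $L^\perp$ and under $\Ad(\exp(p^{-1}L))$. It is \emph{adapted} if it is adapted to some small lattice. In that case put
\[e_\Omega(\exp Y)=\int_\Omega\psi(-\kappa(\xi,Y))\,d\xi\qquad(Y\in L),\]
and extend $e_\Omega$ by zero to $G(\Q_p)$. The integral vanishes for $Y\notin L$, so $e_\Omega$ does not depend on $L$.

We use Howe's theorem \cite{Howe} in the following form: if $\Omega$ and $\Omega'$ are adapted to the same small lattice, then
\begin{equation}\label{howe}
e_\Omega*e_{\Omega'}=e_{\Omega\cap\Omega'}.
\end{equation}
Our constants cover $p=2$. Indeed, the first lemma of \cite[\S2.2]{BS}, applied to $p^{-1}\log(e^{pY}e^{pZ})$, gives Lie series $A,B$ which converge on $L\times L$, take values in $p^{-1}L$, and satisfy $\log(e^Ye^Z)=\Ad(e^A)Y+\Ad(e^B)Z$. The map $(Y,Z)\mapsto(\Ad(e^A)Y,\Ad(e^B)Z)$ differs from the identity by $p$ times an integral power series, so it is a measure preserving bijection of $L\times L$. Hence the convolution in \eqref{howe} can be computed additively.

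Put $E(\Omega)=R(e_\Omega)$. This is an orthogonal projection on $L^2(X)$. We will use two families of adapted sets.
\begin{enumerate}[(a)]
\item For $d\geqslant4$, the set $p^{-d}\Lambda^\perp$ is adapted to $p^4\Lambda$. Its idempotent is the projection onto the $K(d)$-fixed vectors.
\item Let $\Xi\subset\Lambda$ be a union of cosets of $p^m\Lambda$, with $m\geqslant3$, and let $n>2m+c_0$. Then $p^{-n}\Xi$ is adapted to $p^{m+1}\Lambda$. In particular $E(p^{-n}\Xi)$ commutes with multiplication by $K(m)$-fixed test functions.
\end{enumerate}

\begin{lemma}\label{disjoint}
Let $\Omega$ and $\Omega'$ be adapted, possibly to different lattices. If they are disjoint, then $e_\Omega*e_{\Omega'}=0$. If $\Omega\subset\Omega'$, then $E(\Omega')E(\Omega)=E(\Omega)$.
\end{lemma}

\begin{proof}
Both functions are self-adjoint idempotents, and evaluation at $1$ is a trace. With Plancherel's formula on $\g$ this gives
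\[\|e_\Omega*e_{\Omega'}\|_2^2=(e_\Omega*e_{\Omega'})(1)=\mathrm{vol}(\Omega\cap\Omega'),\]
which proves the first claim. For the second, let $\Omega'$ be adapted to $L$, and apply the first claim to $\Omega$ and $p^{-n}L\setminus\Omega'$ for large $n$. The operator $E(p^{-n}L)$ averages over $\exp(p^nL^\perp)$, so it tends strongly to the identity.
\end{proof}

\subsection{Mackey theory}
The next lemma is a form of the standard fact that two types in one irreducible representation must intertwine; compare \cite{MP}. Put $c_1=c_0+5$.

\begin{lemma}\label{mackey}
Let $\pi$ be an irreducible smooth representation of $G(\Q_p)$ with $\pi^{K(d)}\neq0$, where $d\geqslant4$. There is $t_\pi\in\Q_p$ with the following property. Every adapted $\Omega$ with $\pi(e_\Omega)\neq0$ contains an element $\xi$ which is conjugate into $p^{-d}\Lambda^\perp$ and satisfies $\gamma(\xi)\in t_\pi+p^{-d-c_1}\Z_p$.
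\end{lemma}

\begin{proof}
Partition $p^{-d}\Lambda^\perp$ according to the value of $\gamma$ modulo $p^{-d-c_1}\Z_p$. This value is unchanged by translation by $p^{-4}\Lambda^\perp$, so each part is adapted to $p^4\Lambda$. By (a), some part $\Omega_0$ has $\pi(e_{\Omega_0})\neq0$. Take $t_\pi\in\gamma(\Omega_0)$. If $\pi(e_\Omega)\neq0$, irreducibility gives $g$ with $\pi(e_\Omega)\pi(g)\pi(e_{\Omega_0})\neq0$. Then $\Omega$ meets $\Ad(g)\Omega_0$ by Lemma \ref{disjoint}.
\end{proof}

\begin{cor}\label{nilpotent}
Let $\Xi\subset\Sigma$ be compact and open, and contain no nilpotent element. For $\pi$ and $d$ as in Lemma \ref{mackey}, we have $\pi(e_{p^{-n}\Xi})=0$ once $n-d$ is large in terms of $\Xi$.
\end{cor}

\begin{proof}
After subdividing $\Xi$, some homogeneous invariant polynomial of degree $h>0$ is bounded away from zero on it. Its absolute value is $\gg p^{nh}$ on $p^{-n}\Xi$, and $\ll p^{dh}$ on the conjugates of $p^{-d}\Lambda^\perp$.
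\end{proof}

The invariance comes from the following proposition. Multiplication by a non-trivial eigenfunction of a unipotent group shifts the value of $\gamma$, and Lemma \ref{mackey} forbids such a shift within one representation.

\begin{proposition}\label{selection}
Let $\Psi$ be a test function, $k\geqslant0$, and $e_0\in\Sigma$ nilpotent. Put $Y=p^{-k}e_0$, and write $\Psi=\sum_\chi\Psi_\chi$ as a finite sum of eigenfunctions for distinct characters $\chi$ of $\exp(\Z_pY)$. There are a compact open neighbourhood $\Xi_0$ of $e_0$ in $\Sigma$ and a constant $c_2$ with the following properties.
\begin{enumerate}
\item For nilpotent $e\in\Xi_0$, we have $R(\exp(p^{-k}e))\Psi=R(\exp Y)\Psi$.
\item Let $\pi,\pi'$ be irreducible representations with non-zero $K(d)$-fixed vectors, where $d\geqslant4$. Let $n\geqslant d+c_2$, and let $\Xi\subset\Xi_0$ be such that $p^{-n}\Xi$ is adapted. Suppose that $v,v'$ lie in the image of $E(p^{-n}\Xi)$ and generate multiples of $\pi,\pi'$. Then $\langle\Psi_\chi v,v'\rangle\neq0$ for at most one $\chi$. If $\pi\simeq\pi'$, this can only be $\chi=1$.
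\end{enumerate}
\end{proposition}

\begin{proof}
By the Jacobson--Morozov theorem, $Y\in p^4\Lambda_1$ for some conjugate $\Lambda_1$ of $\Lambda$. Let $L_0=p^s\Lambda_1$, with $s\geqslant4$ so large that $\exp L_0$ fixes $\Psi$. Put $L=\Z_pY+L_0$. Then $[L,L]\subset p^4L_0$. Hence $L$ is small, $\exp$ induces a group isomorphism $L/L_0\simeq\exp L/\exp L_0$, and $Y+L_0$ is stable under $\Ad(\exp(p^{-1}L))$. Put $\Xi_0=\Sigma\cap(e_0+p^kL_0)$. Then (1) holds.

The characters of $\exp L/\exp L_0$ are $\exp Z\mapsto\psi(\kappa(\eta,Z))$, for $\eta\in L_0^\perp/L^\perp$. They are determined by their restrictions to $\exp(\Z_pY)$, so we may write $\Psi_\eta$ in place of $\Psi_\chi$. For $\Omega$ adapted to $L$, the definition of $e_\Omega$ gives
\begin{equation}\label{twist}
E(\Omega)(\Psi_\eta v)=\Psi_\eta\,E(\Omega-\eta)v.
\end{equation}

Put $n'=n-k$. If $c_2$ is large enough, then
\[n'\geqslant d+c_1,\qquad p^{n'}L_0^\perp\subset L_0,\qquad p^{n'}\gamma(L_0^\perp)\subset\Z_p.\]
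For $t\in\Q_p/p^{-n'}\Z_p$, let $\Omega_t$ be the set of $\xi\in p^{-n'}(Y+L_0)$ with $\gamma(\xi)\in t$. Expanding $\gamma(\xi+\eta)$, we find
\begin{equation}\label{shift}
\Omega_t+\eta=\Omega_{t+p^{-n'}\kappa(Y,\eta)}\qquad(\eta\in L_0^\perp).
\end{equation}
An element $\eta\in L_0^\perp$ lies in $L^\perp$ if and only if $\kappa(Y,\eta)\in\Z_p$. In particular each $\Omega_t$ is adapted to $L$.

The sets $\Omega_t$ partition $p^{-n'}(Y+L_0)$, which contains $p^{-n}\Xi$. Lemmas \ref{disjoint} and \ref{mackey} therefore give $v=E(\Omega_{t_\pi})v$ and $v'=E(\Omega_{t_{\pi'}})v'$. By \eqref{twist},
\[\langle\Psi_\eta v,v'\rangle=\langle\Psi_\eta\,E(\Omega_{t_{\pi'}}-\eta)v,v'\rangle.\]
By \eqref{shift}, this vanishes unless $\kappa(Y,\eta)\equiv p^{n'}(t_{\pi'}-t_\pi)$ modulo $\Z_p$. This congruence determines $\eta$ modulo $L^\perp$. If $\pi\simeq\pi'$ we take $t_{\pi'}=t_\pi$, and it forces $\eta\in L^\perp$.
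\end{proof}

\subsection{Proof of Theorem \ref{lift}}
We may assume that $d_j\geqslant4$ and that $j$ is large. Put $m_j=\lfloor n_j/3\rfloor$. Since $p^{-n_j}\Lambda\subset p^{-n_j}\Lambda^\perp$, we have $E(p^{-n_j}\Lambda)\varphi_j=0$. On the other hand $E(p^{-n}\Lambda)\varphi_j=\varphi_j$ for large $n$. So there is a finite orthogonal decomposition
\begin{equation}\label{decomp}
\varphi_j=\sum_{n>n_j}E(p^{-n}\Sigma)\varphi_j.
\end{equation}
Choose a point $e_C$ in each coset $C\subset\Sigma$ of $p^{m_j}\Lambda$, and define a probability measure on $X\times\Sigma$ by
\[\nu_j=\sum_{n>n_j}\sum_C|E(p^{-n}C)\varphi_j|^2dx\otimes\delta_{e_C}.\]
Let $\Psi$ be a test function and let $\Xi\subset\Sigma$ be compact and open. For large $j$, the projections $E(p^{-n}C)$ are mutually orthogonal and commute with $\Psi$, by (b). Thus
\begin{equation}\label{nuj}
\nu_j(\Psi\otimes1_\Xi)=\sum_{n>n_j}\int_X\Psi\,|E(p^{-n}\Xi)\varphi_j|^2dx,\qquad\nu_j(\Psi\otimes1_\Sigma)=\int_X\Psi\,|\varphi_j|^2dx.
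\end{equation}
Pass to a subsequence along which $|\varphi_j|^2dx$ tends to the given limit and $\nu_j$ tends vaguely to some $\nu$. By (N\ref{N4}), $\nu$ is an arithmetic limit. By \eqref{nuj} it has the required projection. By Corollary \ref{nilpotent}, almost every $e$ is nilpotent.

Now let $\Psi$ have compact support, and take $k,e_0,Y,\Xi_0$ as in Proposition \ref{selection}. The function $\Psi-R(\exp Y)\Psi$ is a linear combination of the $\Psi_\chi$ with $\chi\neq1$. So \eqref{nuj} and part (2) of the proposition give
\[\nu\big((\Psi-R(\exp Y)\Psi)\otimes1_\Xi\big)=0\]
for every compact open $\Xi\subset\Xi_0$. By part (1), $\nu_e(\Psi)=\nu_e(R(\exp(p^{-k}e))\Psi)$ for almost every $e\in\Xi_0$. Finitely many sets $\Xi_0$ cover the nilpotent elements of $\Sigma$, so this holds for almost every $e$. Let $k$ vary, and let $\Psi$ run over a countable uniformly dense subset of $C_c(X)$. The elements $\exp(p^{-k}e)$ generate a dense subgroup of $\exp(\Q_pe)$, and the theorem follows. \qed

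\section{Mass on the singular set}\label{s:sing}

Let $\mathcal S\subset X\times\Sigma$ be the set of pairs $(G(\Q)g,e)$ such that $\Ad(g_p)e\in\mathfrak h\otimes\Q_p$ for some proper $\Q$-subspace $\mathfrak h$ of $\Lie(G)$. It is a Borel set, stable under $K^S$ and under $G(\Q_\ell)$ for all $\ell\neq p$.

\begin{thm}\label{singular}
Every arithmetic limit gives measure zero to $\mathcal S$.
\end{thm}

Only finitely many highest weights occur in the exterior algebra of $\Lie(G)$. We can therefore fix $\ell\in\mathcal P$ so large that, for each of them, the Weyl module in characteristic $\ell$ is an irreducible $G(\mathbb F_\ell)$-module \cite{Jan}. In this section $K=K_\ell$.

Call a finite $K$-invariant Borel measure $\rho$ on a right $G(\Q_\ell)$-space a \emph{Hecke measure} if, for every dominant $\lambda$ and every Borel set $A$, we have
\begin{align}
\rho(A)&\leqslant4^D\sum_{i=1}^D\ \sum_{u\in U^0/a^iU^0a^{-i}}\rho(A\cdot ua^i),\label{H1}\\
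\rho(A)&\leqslant C_\lambda\sum_{g\in\mathcal E_\lambda}\rho(A\cdot g),\label{H2}
\end{align}
where $a=\lambda(\ell)$. These are inequalities between measures, so they pass to sums and to vague limits. By (N\ref{N2}) and (N\ref{N3}), arithmetic limits are Hecke measures. The property is also preserved by restriction to an invariant Borel set, and by equivariant pushforward.

\subsection{Convex functions on the building}
Let $V$ be a non-trivial irreducible summand of the exterior algebra of $\Lie(G)\otimes\Q_\ell$, with highest weight $\chi$. Give $V$ the norm defined by its Weyl lattice, and the right action $w\cdot g=g^{-1}w$. Write $w=\sum_\eta w_\eta$ for the weight decomposition.

Let $\mathcal B$ be the building of $G(\Q_\ell)$, and $o$ the vertex with stabilizer $K$. Identify the apartment of $T$ with $\mathcal A=X_*(T)\otimes\R$ in such a way that $\lambda(\ell)o=\lambda$. Then $U^0$ fixes the closed antidominant chamber pointwise, and every $K$-orbit in $\mathcal B$ meets this chamber. A rational Weyl invariant inner product on $\mathcal A$ makes $\mathcal B$ a complete CAT(0) space.

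For $w\in V\setminus\{0\}$ there is a function $f_w:\mathcal B\to\R$ determined by
\[f_w(x)=\max_\eta\big(\log_\ell\|w_\eta\|+\langle\eta,x\rangle\big)\quad(x\in\mathcal A),\qquad f_{gw}(gx)=f_w(x).\]
This is the usual map from $\mathcal B$ to the space of norms on $V$; see \cite{Lan}. We have $f_w(o)=\log_\ell\|w\|\in\Z$. Any two points lie in a common apartment, so $f_w$ is convex and $|\chi|$-Lipschitz.

A non-empty closed convex set $\mathcal C\subset\mathcal B$ has a unique point nearest to any given $y\notin\mathcal C$. It is the point $x\in\mathcal C$ such that $[x,y]$ makes an angle of at least $\pi/2$ with every segment in $\mathcal C$ issuing from $x$ \cite[II.2]{BH}. In particular, the nearest point does not change when the geodesic $[x,y]$ is prolonged beyond $y$.

\begin{proposition}\label{nomeasure}
The only Hecke measure on $V\setminus\{0\}$ is zero.
\end{proposition}

\begin{proof}
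Let $\rho$ be a Hecke measure. Let $\mathcal M$ be the set of $w$ such that $f_w$ attains its minimum at $o$. It is closed in $V\setminus\{0\}$ and $K$-stable.

\emph{Step 1: $\rho$ is concentrated on $\mathcal M$.} For $x\in\mathcal B\setminus\{o\}$ and $c\in\Q$, let $A(x,c)$ be the Borel set of those $w$ for which $x$ is the point of $\{f_w\leqslant c\}$ nearest to $o$. For fixed $c$ these sets are pairwise disjoint, and $A(x,c)\cdot k=A(k^{-1}x,c)$ for $k\in K$.

Every $w\notin\mathcal M$ lies in some $A(x,c)$. After translating by $K$, we may suppose that $x\in\mathcal A$ is antidominant. Then $x$ is the point nearest to the origin in a rational polyhedron of $\mathcal A$, so $x$ is rational. The $K$-orbits in $\mathcal B$ are finite, and there are countably many rational pairs $(x,c)$. It is therefore enough to show that $A=A(x,c)$ is null when $x\neq o$ is rational and antidominant.

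Let $\lambda$ be a cocharacter which is a positive multiple of $-x$, and put $a=\lambda(\ell)$. The set $A$ is stable under $U^0$. So \eqref{H1}, applied to $m\lambda$, gives
\[\rho(A)\leqslant4^D\sum_{i=1}^Dq_{im\lambda}\,\rho(A\cdot a^{im}).\]
We will show that $q_{m\lambda}\,\rho(A\cdot a^m)\to0$ as $m\to\infty$.

Let $w\in A$. The point $a^mo=m\lambda$ lies on the prolongation of $[x,o]$ beyond $o$. Hence $x$ is also the point of $\{f_w\leqslant c\}$ nearest to $a^mo$. This means that
\[A\cdot a^m\subset A(x-m\lambda,c).\]
The segment $[o,x-m\lambda]$ contains $a^{-m}o$, so the $K$-orbit of $x-m\lambda$ has at least
\[|Ka^{-m}K/K|=|Ka^mK/K|\geqslant q_{m\lambda}\]
elements. Thus $A\cdot a^m$ has at least $q_{m\lambda}$ pairwise disjoint $K$-translates.

We also have $f_w(x)\leqslant c$ and $f_w(o)\geqslant\lfloor c\rfloor+1$. By convexity, $\log_\ell\|w\cdot a^m\|=f_w(m\lambda)$ tends to infinity, uniformly in $w\in A$. So there are numbers $r_m\to\infty$ with
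\[q_{m\lambda}\,\rho(A\cdot a^m)\leqslant\rho(\{w:\|w\|\geqslant r_m\}).\]
The right hand side tends to zero, because $\rho$ is finite.

\emph{Step 2: $\rho(\mathcal M)=0$.} Let $A=\{w\in\mathcal M:\|w_\chi\|=\|w\|\}$. The reduction of the lattice is irreducible, so finitely many $K$-translates of $A$ cover $\mathcal M$. Let $\lambda$ be a cocharacter which the inner product identifies with a positive multiple of $\chi$, and put $a=\lambda(\ell)$.

For $w\in A$ we have $f_w(ao)=f_w(o)+|\chi||\lambda|$. Since $f_w$ is $|\chi|$-Lipschitz, $o$ is the point of $\{f_w\leqslant f_w(o)\}$ nearest to $ao$. For $g\in\mathcal E_\lambda$, the point $go$ differs from $o$ and is within distance $|\lambda|$ of $ao$. Uniqueness of the nearest point gives $f_w(go)>f_w(o)$, and so $w\cdot g\notin\mathcal M$. Now \eqref{H2} and Step 1 give $\rho(A)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{singular}}
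A $\Q$-basis of $\Lie(G)$ defines norms $\|\cdot\|_v$ on the completions of its exterior algebra. Let $(G(\Q)g,e)\in\mathcal S$. There is a smallest $\Q$-subspace $\mathfrak h$ with $\Ad(g_p)e\in\mathfrak h\otimes\Q_p$. Put $i=\dim\mathfrak h$, so that $0<i<\dim G$. Up to sign, there is a unique generator $\omega$ of $\bigwedge^i\mathfrak h$ with
\[\|\Ad(g_v^{-1})\omega\|_v=1\ \text{ for all finite }v\neq\ell,\qquad1\leqslant\|\Ad(g_\infty^{-1})\omega\|_\infty<\ell.\]
Replacing $g$ by $g_0g$ with $g_0\in G(\Q)$ replaces $\omega$ by $\pm\Ad(g_0)\omega$. Moreover $\omega$ does not depend on $g_\ell$. So $w=\pm\Ad(g_\ell^{-1})\omega$ is a well-defined Borel function on $\mathcal S$, equivariant for the right action of $G(\Q_\ell)$.

As $G$ is almost simple over $\Q$, the space $\mathfrak h$ is not an ideal, and $w$ is not $G$-invariant. Fix a decomposition of the exterior algebra over $\Q_\ell$ into irreducible summands. For a non-trivial summand $V$, let $\mathcal S_V\subset\mathcal S$ be the invariant Borel set on which the $V$-component of $w$ is non-zero. These finitely many sets cover $\mathcal S$.

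Restrict an arithmetic limit $\nu$ to $\mathcal S_V$, and push it forward by the $V$-component of $w$, giving each sign weight $1/2$. The result is a Hecke measure on $V\setminus\{0\}$ of total mass $\nu(\mathcal S_V)$. This mass is zero by Proposition \ref{nomeasure}. \qed

\section{Mass in the cusps}\label{s:cusp}

The last ingredient involves no condition at $p$ or at infinity.

\begin{proposition}\label{tight}
For every $\varepsilon>0$ there is a compact subset of $X$ outside which every negative eigenform of norm one has mass at most $\varepsilon$.
\end{proposition}

We may assume that $G$ is isotropic. Implied constants in this section do not depend on the eigenform $\varphi$, which has norm one.

\subsection{Reduction theory}
Let $A_0$ be the maximal $\Q$-split torus in the centre of $M$, and $\Delta$ the set of its simple roots. Let $H:G(\A)\to X_*(A_0)\otimes\R$ be the Harish-Chandra map for a good maximal compact subgroup containing $K^S$. By reduction theory \cite{God}, there is $T_0\in\R$ such that
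\[\mathfrak S=\{y\in P(\Q)\backslash G(\A):\alpha(H(y))\geqslant T_0\text{ for all }\alpha\in\Delta\}\]
maps onto $X$ with fibres of bounded cardinality. The subset of $\mathfrak S$ cut out by upper bounds on all the $\alpha(H(y))$ is compact.

Fix $\alpha\in\Delta$, and a cocharacter $\lambda$ of $A_0$ with $\langle\alpha,\lambda\rangle>0$ which is killed by the other simple roots. Give $P(\Q)\backslash(G_S\times P(\A^S))$ the measure coming from left Haar measure. Its quotient by $P(\A^S)\cap K^S$ is the measure space $P(\Q)\backslash G(\A)/K^S$. Let $\mathcal Z$ be the subset on which $\alpha'\circ H\geqslant T_0$ for all $\alpha'\in\Delta\setminus\{\alpha\}$. Put
\[t=\frac{\alpha\circ H-T_0}{\langle\alpha,\lambda\rangle}:\mathcal Z\to\R,\qquad f(x)=\|1_{t\geqslant x}\,\varphi\|_{L^2(\mathcal Z)}\quad(x\geqslant0).\]
Then $f(0)\ll1$. The function $f$ is continuous, and it decays faster than any exponential because $\varphi$ is a cusp form. Proposition \ref{tight} will follow once we prove, for every $\alpha$, the uniform bound
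\begin{equation}\label{decay}
f(x)\ll e^{-W(x)},\qquad\text{where }W(x)=\frac{x}{4D}-\sqrt x.
\end{equation}

For $\ell\in\mathcal P$, choose the Borel subgroup $TU$ with $A_0\subset T\subset M$ and $TU\subset P$, so that $\lambda$ is dominant. Right translation by $\lambda(\ell)\in P(\Q_\ell)$ preserves $\mathcal Z$ and lowers $t$ by $\log\ell$. After multiplication by $q_\lambda^{1/2}$ it is unitary on $L^2(\mathcal Z)$. Hence
\[\Theta_\ell=q_\lambda^{1/2}\int_{N(\Z_\ell)}R(u\lambda(\ell))\,du\]
is a contraction of $L^2(\mathcal Z)$, where $du$ has mass one. On Iwahori-fixed functions it agrees with the operator $\Theta_\lambda$ of Section \ref{ss:negative}. For $\ell\neq\ell'$, the operator $\Theta_\ell$ commutes with $\Theta_{\ell'}$ and with its adjoint. Finally,
\begin{equation}\label{commute}
e^{zt}\,\Theta_\ell\,e^{-zt}=\ell^z\,\Theta_\ell\qquad(z\in\mathbb C).
\end{equation}
Let $Q_\ell$ be the polynomial given by (N\ref{N1}).

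\subsection{An uncertainty inequality}

\begin{lemma}\label{uncertainty}
Let $s\geqslant0$, $\beta\geqslant(1+\ell^s)^D$, and $0<\theta\leqslant\pi/(D\log\ell)$. For $0\leqslant h\leqslant D$ put
\[Q_{\ell,h}=Q_\ell(\ell^{s+ih\theta}\Theta_\ell),\qquad J_{\ell,h}=1-\beta^{-2}Q_{\ell,h}^*Q_{\ell,h}.\]
Then $0\leqslant J_{\ell,h}\leqslant1$, and there is $c>0$, depending only on $D$, such that
\[\|J_{\ell,D}\cdots J_{\ell,0}\|^2\leqslant1-c\,\theta^{2D}\beta^{-2}.\]
\end{lemma}

\begin{proof}
The roots of $Q_\ell$ have absolute value at least one, so $\|Q_{\ell,h}\|\leqslant\beta$. This gives the first claim, and also
\begin{equation}\label{Jbounds}
\|J_{\ell,h}v-v\|\leqslant\beta^{-1}\|Q_{\ell,h}v\|,\qquad\|J_{\ell,h}v\|^2\leqslant\|v\|^2-\beta^{-2}\|Q_{\ell,h}v\|^2.
\end{equation}
Put $\zeta=\ell^{i\theta}$, and define $b_0,\dots,b_D$ by
\[\sum_{h=0}^Db_hz^h=\prod_{m=1}^D\frac{z-\zeta^m}{1-\zeta^m}.\]
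Then $\sum|b_h|\ll\theta^{-D}$. Since $Q_\ell(0)=1$, we have $\sum_hb_hQ_{\ell,h}=1$.

Let $v_0$ be a unit vector. Put $v_{h+1}=J_{\ell,h}v_h$ and $\varepsilon_h=\beta^{-1}\|Q_{\ell,h}v_h\|$. By \eqref{Jbounds} we have $\|v_h-v_0\|\leqslant\varepsilon_0+\dots+\varepsilon_{h-1}$, and so $\|Q_{\ell,h}v_0\|\leqslant\beta(\varepsilon_0+\dots+\varepsilon_h)$. Therefore
\[1=\Big\|\sum_hb_hQ_{\ell,h}v_0\Big\|\ll\theta^{-D}\beta\sum_h\varepsilon_h.\]
But \eqref{Jbounds} also gives $\|v_{D+1}\|^2\leqslant1-\sum_h\varepsilon_h^2$. We conclude by Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Proposition \ref{tight}}
Let $x_0\geqslant0$ maximize $f(x)e^{W(x)}$. If $x_0\ll1$, then \eqref{decay} follows from $f(x_0)\leqslant f(0)\ll1$. We suppose that $x_0$ is large and derive a contradiction. Below, $o(1)$ refers to $x_0\to\infty$ and is uniform in $\varphi$.

Put $s=W'(x_0)$, so that $0<s<1/(4D)$. For $x\geqslant0$ we have
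\[W(x)-W(x_0)-s(x-x_0)=\frac{(\sqrt x-\sqrt{x_0})^2}{2\sqrt{x_0}}.\]
Let $\Phi=f(x_0)^{-1}e^{s(t-x_0)}1_{t\geqslant0}\,\varphi$. Then $\|\Phi\|\geqslant1$, and the choice of $x_0$ gives
\[\|1_{x\leqslant t\leqslant x+1}\,\Phi\|\ll\exp\Big(-\frac{(\sqrt x-\sqrt{x_0})^2}{2\sqrt{x_0}}\Big).\]
Summing, we see that $\Phi\in L^2(\mathcal Z)$ and
\begin{equation}\label{tails}
\|1_{t\notin[x_0/4,\,4x_0]}\,\Phi\|\ll x_0\,e^{-\sqrt{x_0}/8}.
\end{equation}

We apply Lemma \ref{uncertainty} to the primes $\ell\in\mathcal P$ with $\ell\leqslant y$, where
\[y=x_0^{4D+2},\qquad\beta=2^Dy^{1/4},\qquad\theta=\frac1{16D(D+1)x_0}.\]
Let $J_h$ be the product of the $J_{\ell,h}$ over these primes. The factors commute, so $0\leqslant J_h\leqslant1$. There are $\gg y/\log y$ such primes, and $\theta^{2D}\beta^{-2}\gg x_0^{-4D-1}$. Regrouping the product by primes, we obtain, for some $c'>0$,
\begin{equation}\label{small}
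\|J_D\cdots J_0\|\leqslant\exp(-c'x_0/\log x_0).
\end{equation}

We now show that this operator moves $\Phi$ only a little. By (N\ref{N1}) and \eqref{commute}, the function $Q_{\ell,0}\Phi$ vanishes where $t\geqslant D\log\ell$. Its remaining values depend only on the restriction of $\Phi$ to $\{t<D\log\ell\}$, and $D\log\ell<x_0/4$. Hence \eqref{Jbounds} and \eqref{tails} give
\[\|J_0\Phi-\Phi\|\leqslant\sum_\ell\|J_{\ell,0}\Phi-\Phi\|\ll y\,x_0\,e^{-\sqrt{x_0}/8}=o(1).\]
By \eqref{commute} we have $J_h=e^{ih\theta t}J_0e^{-ih\theta t}$. Using $\|1-J_0\|\leqslant1$ and \eqref{tails}, we find
\[\|J_h\Phi-\Phi\|\leqslant\|(e^{-ih\theta t}-1)\Phi\|+o(1)\leqslant\frac{\|\Phi\|}{4(D+1)}+o(1).\]
Thus $\|J_D\cdots J_0\Phi-\Phi\|\leqslant\|\Phi\|/4+o(1)$. As $\|\Phi\|\geqslant1$, this contradicts \eqref{small}. \qed

\section{Equidistribution of newforms}

\subsection{Semisimple groups}

\begin{thm}\label{main}
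Let $\varphi_j$ be negative eigenforms of norm one, and let $d_j,n_j\geqslant0$ satisfy $n_j-d_j\to\infty$. Suppose that:
\begin{enumerate}
\item the representation of $G(\Q_p)$ generated by $\varphi_j$ has a bounded number of isomorphism classes of irreducible constituents;
\item each of these constituents has a non-zero $K(d_j)$-fixed vector;
\item $\varphi_j$ is orthogonal to $L^2(X)^{K(n_j)}$.
\end{enumerate}
Then the measures $|\varphi_j|^2dx$ equidistribute on $X$.
\end{thm}

We use the measure classification of Ratner \cite{Rat} and Margulis--Tomanov \cite{MaTo}, in the arithmetic form of \cite[Theorem 2]{Tom}. Let $\sigma$ be a probability measure on $\Gamma\backslash G_S$ which is invariant and ergodic under a one-parameter unipotent subgroup $U_1\subset G(\Q_p)$. Then there are a connected $\Q$-subgroup $H\subset G$, a subgroup $H'$ of finite index in $H_S$, and $g\in G_S$ with $gU_1g^{-1}\subset H'$, such that $\sigma$ is the $g^{-1}H'g$-invariant measure on the closed orbit $\Gamma\backslash\Gamma H'g$.

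\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $d_j\geqslant4$.

\emph{The isotypic case.} Suppose first that there is only one isomorphism class for each $j$. Let $\mu$ be a vague limit of the $|\varphi_j|^2dx$. By Proposition \ref{tight} it is a probability measure, and it suffices to show that $\mu=dx$. Take $\nu$ as in Theorem \ref{lift}. By Theorem \ref{singular}, for almost every $e$ the measure $\nu_e$ vanishes on $\mathcal S_e=\{x:(x,e)\in\mathcal S\}$.

Fix such an $e$ which also satisfies the conclusion of Theorem \ref{lift}. Push $\nu_e$ forward to $\Gamma\backslash G_S$, and decompose it into ergodic components for $\exp(\Q_pe)$. Almost every component $\sigma$ vanishes on the image of $\mathcal S_e$. Let $H,H',g$ be attached to such a $\sigma$. For $h\in H'$ we have $\Ad(h_pg_p)e\in\Lie(H)\otimes\Q_p$. If $H\neq G$, the whole support of $\sigma$ would lie in the image of $\mathcal S_e$. So $H=G$.

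One-parameter unipotent subgroups are divisible, so the finite index subgroup $g^{-1}H'g$ contains $G^+$. The lift of $\sigma$ to $G_S$ is then left invariant under the dense subgroup $\Gamma G^+$, and is a Haar measure. It follows that $\mu$ and $dx$ have the same image in $X/K^S$. Both are $K^S$-invariant, so $\mu=dx$.

\emph{The general case.} Let $\Psi$ be a test function of mean zero. We must show that $\langle\Psi\varphi_j,\varphi_j\rangle\to0$. By (1), it suffices to show that $\langle\Psi\phi_j,\phi'_j\rangle\to0$ whenever $\phi_j$ and $\phi_j'$ are $G(\Q_p)$-isotypic components of $\varphi_j$. These components again satisfy (3).

Fix $k\geqslant0$. Cover the nilpotent elements of $\Sigma$ by finitely many disjoint compact open sets $\Xi$, each contained in a neighbourhood $\Xi_0$ from Proposition \ref{selection}. Put $v_{n,\Xi}=E(p^{-n}\Xi)\phi_j$ and $v'_{n,\Xi}=E(p^{-n}\Xi)\phi'_j$. For large $j$, equation \eqref{decomp}, Corollary \ref{nilpotent} and property (b) of Section \ref{s:inv} give
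\[\langle\Psi\phi_j,\phi_j'\rangle=\sum_{n>n_j}\sum_\Xi\langle\Psi v_{n,\Xi},v'_{n,\Xi}\rangle.\]
By Proposition \ref{selection}, each term equals $\langle\Psi_\chi v_{n,\Xi},v'_{n,\Xi}\rangle$ for a single $\chi$. The functions $\Psi_\chi$ which occur belong to a finite set independent of $j$.

By Lemma \ref{disjoint}, $v_{n,\Xi}$ is orthogonal to the $K(n_j-c_0)$-fixed vectors. So the isotypic case applies to every sequence obtained by choosing and normalizing one non-zero $v_{n,\Xi}$ for each $j$. Testing against $|\Psi_\chi|^2$, we conclude that
\[\|\Psi_\chi v_{n,\Xi}\|\leqslant(\|\Psi_\chi\|_2+o(1))\|v_{n,\Xi}\|\]
as $j\to\infty$, uniformly in $n$, $\Xi$ and $\chi$. Since $\Psi_\chi$ is the projection of $\Psi$ to an eigenspace of some group $\exp(p^{-k}\Z_pe_0)$, we also have
\[\|\Psi_\chi\|_2^2\leqslant\varepsilon_k:=\sup_{e_0}\int_{\Z_p}\big|\langle R(\exp(sp^{-k}e_0))\Psi,\Psi\rangle\big|\,ds,\]
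where $e_0$ runs over the nilpotent elements of $\Sigma$. By Cauchy--Schwarz,
\[\limsup_j|\langle\Psi\phi_j,\phi_j'\rangle|\leqslant\varepsilon_k^{1/2}.\]

By strong approximation, no non-compact factor of $G(\Q_p)$ fixes a non-zero vector of mean zero in $L^2(X)$. The Howe--Moore theorem \cite{HM} then shows that $\langle R(g)\Psi,\Psi\rangle\to0$ as $g\to\infty$ in $G(\Q_p)$. As $|s|\to\infty$, the element $\exp(se_0)$ tends to infinity uniformly in $e_0$. Hence $\varepsilon_k\to0$, which completes the proof.
\end{proof}

\subsection{Parabolic level}
Let $Q$ be a proper parabolic subgroup of $G_{\Q_p}$, and put
\[K_Q(n)=(Q(\Q_p)\cap K_p)\,K(n).\]
We call a form \emph{new of level $p^n$ with respect to $Q$} if it is fixed by $K_Q(n)$ and orthogonal to $L^2(X)^{K_Q(n-1)}$.

\begin{cor}\label{parabolic}
Let $\varphi_j$ be negative eigenforms of norm one which satisfy condition (1) of Theorem \ref{main}. If $\varphi_j$ is new of level $p^{n_j}$ with respect to $Q$, and $n_j\to\infty$, then the measures $|\varphi_j|^2dx$ equidistribute.
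\end{cor}

\begin{proof}
Write $n=n_j$. The projection of $\varphi_j$ to the $K(n-1)$-fixed vectors is fixed by $K_Q(n)K(n-1)=K_Q(n-1)$. It is therefore zero, and condition (3) holds with $n-1$ in place of $n_j$.

Choose a cocharacter $\lambda$ such that $\Lie(Q)$ is the sum of its non-negative weight spaces in $\g$. Let $h$ be its largest weight, and let $\overline U$ be the unipotent radical of the opposite parabolic subgroup. There is a constant $c$ such that, for large $d$,
\[K(d)\subset\big(Q\cap K(d-c)\big)\big(\overline U\cap K(d-c)\big).\]
Put $m=\lfloor n/(h+1)\rfloor$ and $d=n-m+c'$, where $c'$ is a large constant. Conjugation by $\lambda(p)^{-m}$ expands $\Lie(Q)$ by $O(p^{mh})$ and scales $\Lie(\overline U)$ by $O(p^{-m})$. Since $mh\leqslant n-m$, it carries the first factor into $Q\cap K_p$ and the second into $K(n)$. Thus $K_Q(n)$ contains a conjugate of $K(d)$.

Every constituent of the representation generated by $\varphi_j$ has a non-zero $K_Q(n)$-fixed vector, and hence a non-zero $K(d)$-fixed vector. As $n-1-d\to\infty$, Theorem \ref{main} applies.
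\end{proof}

\subsection{Siegel modular forms}

\begin{thm}\label{siegel}
Fix $g\geqslant1$, a prime $p$, and $N_0\geqslant1$ prime to $p$. Let $F_n\neq0$ be Siegel cusp forms of degree $g$ and weight $k_n\geqslant g+1$ on $\Gamma_0(N_0p^n)$, with $n\to\infty$. Suppose that $F_n$ is a Hecke eigenform at all primes not dividing $N_0p$, and is orthogonal to the cusp forms of weight $k_n$ on $\Gamma_0(N_0p^{n-1})$. Then the pushforward of the mass of $F_n$ to $\Gamma_0(N_0)\backslash\mathbb H_g$ converges to the invariant probability measure, against all bounded continuous functions.
\end{thm}

We need three known results.
\begin{enumerate}[(S1)]
\item\label{S1} A cuspidal automorphic representation $\pi$ of $\Sp_{2g}(\A)$ has a parameter $\boldsymbol\psi=\boxplus_i\tau_i[b_i]$. Here the $\tau_i$ are self-dual unitary cuspidal representations of $\GL_{m_i}(\A)$, with $\sum m_ib_i=2g+1$. The parameter is determined by the Satake parameters of $\pi$ at almost all primes, and each $\pi_v$ lies in the packet of $\boldsymbol\psi_v$ \cite[Theorem 1.5.2]{Art}; see also \cite{AGIKMS,HD}. If $\pi_\ell$ is unramified, then $\boldsymbol\psi_\ell$ is unramified and gives its Satake parameter. The infinitesimal character of $\pi_\infty$ is that of $\boldsymbol\psi_\infty$. For the last two statements see \cite[\S4.1]{Tai}.
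\item\label{S2} A regular algebraic, essentially self-dual, cuspidal representation of $\GL_m(\A)$ is essentially tempered at every finite place \cite{Clo,Car}; see \cite[Theorem 2.1.1]{BLGGT}.
\item\label{S3} If $\boldsymbol\psi_p$ is bounded on the Weil group, then the size of its packet is bounded in terms of $g$. Indeed, M\oe glin's construction indexes the packet by a subset of the choices of a sign and of an integer between $0$ and $g$ for each Jordan block \cite{Xu}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{siegel}]
Take $G=\Sp_{2g}\subset\SL_{2g}$. Let $S$ consist of $\infty$ and the primes dividing $N_0p$, let $\mathcal P$ consist of all other primes, and let $Q$ be the Siegel parabolic subgroup. Let $\varphi_n$ be the adelic lift of $F_n$, scaled to have norm one. It is fixed by $K_Q(n)$. Its projection to the $K_Q(n-1)$-fixed vectors is the lift of a cusp form on $\Gamma_0(N_0p^{n-1})$, and so vanishes. Thus $\varphi_n$ is new of level $p^n$ with respect to $Q$.

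Decompose the automorphic representation generated by $\varphi_n$ into irreducible ones. They have the same Satake parameters outside $S$, and hence a common parameter $\boldsymbol\psi$ by (S\ref{S1}). In the standard representation of the dual group, their infinitesimal character has eigenvalues
\[0,\ \pm(k_n-1),\ \dots,\ \pm(k_n-g).\]
These are distinct integers, because $k_n\geqslant g+1$. So, for each $i$, one of $\tau_i$ and $\tau_i\otimes|\det|^{1/2}$ is regular algebraic. By (S\ref{S2}), the parameter $\boldsymbol\psi_\ell$ is bounded on the Weil group for every prime $\ell$.

For $\ell\notin S$ this says that the representation generated by $\varphi_n$ is of Arthur type. So $\varphi_n$ is a negative eigenform, by Proposition \ref{arthurneg}. For $\ell=p$, it allows us to apply (S\ref{S3}), which gives condition (1) of Theorem \ref{main}. By Corollary \ref{parabolic}, the measures $|\varphi_n|^2dx$ equidistribute on $X$. Their images under the projection $X\to\Gamma_0(N_0)\backslash\mathbb H_g$ are the measures in the statement.
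\end{proof}

\end{document}
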